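# Overscreening and Fractional Entropy of an Impurity Spin Interacting with a Multichannel Fermi Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Kondo model of a spin 1/2 coupled antiferromagnetically to $k\ge2$ channels of an ideal Fermi gas, with a smooth particle-hole symmetric cutoff. For every sufficiently small fixed coupling, we prove that the low-energy spectrum in large volume obeys the fusion rule conjectured by Affleck and Ludwig. We also prove that the impurity entropy tends to $\log(2\cos\frac{\pi}{k+2})$ at zero temperature, and that the one-particle scattering amplitude tends to its predicted non-Fermi-liquid value. The proof is based on particle-hole pair operators shifted by the impurity spin. It uses neither integrability nor a renormalization group.

## 1 Introduction

A magnetic impurity in a metal is screened by the conduction electrons at low temperature. Nozières and Blandin [NB80] predicted that the screened state is not a Fermi liquid if several equivalent channels compete for one spin 1/2. This overscreened Kondo effect has become a standard example of quantum criticality and has been observed in nanostructures [Pot07, Ift18]. Its best-known signature is a residual entropy $\log g$ with a non-integer degeneracy $g$, equal to $\sqrt2$ for two channels.

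The value of $g$ was found by the Bethe ansatz [AD84, TW84], which requires an integrable regularization and the string hypothesis. Affleck and Ludwig [AL91a, AL91b, AL93] assumed that the impurity turns into a conformal boundary condition and postulated a fusion rule to select it. This *fusion hypothesis* predicts the finite-size spectrum, the entropy and the scattering amplitude. It agrees with numerical renormalization [ALPC92] and with a solvable anisotropic two-channel model [EK92]. Rigorous results exist for a hierarchical one-channel model [BGJ15], but we know of no proof of the overscreened predictions.

In this article, we prove these three predictions at weak coupling. Our approach resembles the treatment of a spinless impurity by Hoang and Pickl [HP24], which builds on [BNPSS20]. There the gas is described by particle-hole pair operators. The kinetic energy is replaced by a quadratic expression that has almost the same commutators with them, and the impurity acts by shifting them. For a spin, the shift is operator-valued:
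$$\mathcal J_n=J_n+S .$$
Affleck [Aff90] observed that this shift formally completes the square at one special coupling of order one. We show that, at every small antiferromagnetic coupling, the Hamiltonian acts on low-energy states as a quadratic expression in the $\mathcal J_n$.

The error in the relevant commutator is a bounded operator which measures the unscreened spin. We prove that in the limit it obeys the $\mathfrak{su}(2)$ relations and has norm below 1/2, so it must vanish. It then remains to identify the representation of the $\mathcal J_n$. For this we use an entropy bound, obtained by placing many impurities in a row.

### 1.1 The microscopic model

We use the usual radial description, in which each channel is a right-moving fermion with linear dispersion. On $[-L/2,L/2)$ let
$$\psi_\nu(x)=L^{-1/2}\sum_{p\in\frac{2\pi}{L}(\mathbb Z+\frac12)}e^{ipx}a_{p,\nu},\qquad \nu=(\sigma,\mu)\in\{+,-\}\times\{1,\dots,k\},$$
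where $\sigma$ is the spin and $\mu$ the channel. Put $\psi^*_\nu(u)=\int u\,\psi_\nu^*$, with adjoint $\psi_\nu(u)$. The Fermi sea $\Omega$ has all negative momenta filled, and $\mathcal F$ is the Fock space of its particles and holes.

Let $\mathbf S=\frac12\boldsymbol\sigma$ act on $\mathbb C^2$. The Hamiltonian on $\mathbb C^2\otimes\mathcal F$ is
$$\mathbb H_L=\mathbb H_0+\mathbb V,\qquad \mathbb H_0=\sum_{p,\nu}p:\!a^*_{p,\nu}a_{p,\nu}\!:\ \ge0,\qquad \mathbb V=\lambda\,\mathbf S\cdot\mathbf s,\tag{1.1}$$
where
$$\mathbf s=\frac12\sum_{\mu,\sigma,\sigma'}\psi^*_{\sigma\mu}(v)\,\boldsymbol\sigma_{\sigma\sigma'}\,\psi_{\sigma'\mu}(v).$$
The form factor $v\in C_c^\infty((-d/2,d/2))$ is real and even, with $\|v\|_2\le1$ and
$$\varrho:=|\hat v(0)|^2=\frac1{2\pi}\Big(\int v\Big)^2>0 .$$
Thus $|\hat v(p)|^2$ is the density of states seen by the impurity. We take $L>d$ and note that $\|\mathbb V\|\le\frac34k|\lambda|$.

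### 1.2 Relevant parameters and energy scales

- The coupling $\lambda>0$ is small, but independent of the volume and of the inverse temperature $\beta$.
- We let $L$ and $\beta$ tend to infinity. The results therefore concern energies far below the Kondo scale, roughly $e^{-1/(\varrho\lambda)}$, at which perturbation theory breaks down. We obtain no rate of convergence.
- The shape of $v$ does not affect the limits. Appendix B extends the spectrum and the value of $g$ to even Schwartz functions, including smooth bands of finite width.

## 2 Preliminaries

**Pair operators.** The three spin densities $\frac12\sum_\mu:\!\psi_\mu^*\boldsymbol\sigma\psi_\mu\!:$ generate $\mathfrak{su}(2)$. The spin singlets
$$\sum_\sigma:\!\psi^*_{\sigma\mu}\psi_{\sigma\mu'}\!:\,,\qquad \psi_{+\mu}\psi_{-\mu'}+\psi_{+\mu'}\psi_{-\mu}$$
and their adjoints generate $\mathfrak{sp}(k)$, of rank $k$. Let $G=SU(2)\times Sp(k)$, with complexified Lie algebra $\mathfrak g$.

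For $X\in\mathfrak g$, let $J^X(f)$ be the corresponding density integrated against $f$, and put $J_n^X=J^X(e^{-2\pi inx/L})$. These operators are $\mathbb H_0$-bounded. As forms on the domain of $\mathbb H_0$, they satisfy
$$[J_m^X,J_n^Y]=J^{[X,Y]}_{m+n}+m\,\kappa(X,Y)\,\delta_{m+n,0}\tag{2.1}$$
and $[\mathbb H_0,J_n^X]=-\frac{2\pi n}LJ^X_n$. The invariant form $\kappa$ has level $k$ on $\mathfrak{su}(2)$ and level 1 on $\mathfrak{sp}(k)$. For Hermitian $X$ we have $(J_n^X)^*=J_{-n}^X$.

For $y=(y_0,\dots,y_k)\in\mathbb R^{k+1}$ put $\theta_{\sigma\mu}=\sigma y_0/2+y_\mu$. The associated Cartan element $Y$ is defined by $J_0^Y=\sum_{p,\nu}\theta_\nu:\!a^*_{p,\nu}a_{p,\nu}\!:$. A vector has weight $m=(m_0;m_1,\dots,m_k)$ if $Y$ acts on it as $y\cdot m$.

**Shifted pair operators.** Let $S^X$ be the action of $X$ on the impurity, with $\mathfrak{sp}(k)$ acting as zero. The operators
$$\mathcal J_n^X=J_n^X+S^X$$
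again satisfy (2.1). The $\mathcal J^X_0$ generate an action of $G$ which commutes with $\mathbb H_0$ and, since $v$ is real, with $\mathbb V$. Define
$$Q_L^X=S^X-i[\mathbb V,J^X(x)].\tag{2.2}$$
The commutator with $J^X(f)$ replaces one orbital $v$ in $\mathbb V$ by $fv$, so it depends only on $f$ on the support of $v$. In particular, $Q_L^X$ is bounded uniformly in $L$. Since $[\mathbb V,\mathcal J_n^X]=[\mathbb V,J^X(e^{-2\pi inx/L}-1)]$, we obtain
$$\frac L{2\pi}[\mathbb H_L,\mathcal J_n^X]=-n\mathcal J_n^X+nQ_L^X+\mathcal O(n^2/L),\tag{2.3}$$
with the error measured in operator norm.

**Representations.** We use three known facts.

**(R1)** [Kac90, Chapters 10–12]. The irreducible unitary highest weight representations of (2.1) are spaces $\mathcal H_{ab}$ with $a,b\in\{0,\frac12,\dots,\frac k2\}$. The Sugawara operator $\mathbb D$ is quadratic in the pair operators and satisfies $[\mathbb D,J_n^X]=-nJ_n^X$. Its lowest eigenvalue on $\mathcal H_{ab}$ is $h_a+h_b'$, where
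$$h_a=\frac{a(a+1)}{k+2},\qquad h'_b=\frac{b(k+1-b)}{k+2}.$$
The lowest eigenspace is the irreducible representation of $G$ with highest weight $(a;1,\dots,1,0,\dots,0)$, with $2b$ ones. We call it the type $(a,b)$. Both $h$ and $h'$ are strictly increasing, and $h_a+h'_a=a$.

**(R2)** [Has89]. We have $\mathcal F=\bigoplus_a\mathcal H_{aa}$ and $\mathbb H_0=\frac{2\pi}L\mathbb D$.

**(R3)** [KP84; Kac90, Chapter 13]. For $t>0$ put $\tilde t=4\pi^2/t$ and
$$\chi_{ab}=\operatorname{tr}_{\mathcal H_{ab}}e^{-t(\mathbb D-J_0^Y)},\qquad \tilde\chi_{ab}=\operatorname{tr}_{\mathcal H_{ab}}e^{-\tilde t\,\mathbb D+2\pi iJ_0^Y}.$$
Then
$$\chi_{ab}=\mathcal M(t,y)\sum_{l,l'}U_{al}U_{bl'}\,\tilde\chi_{ll'},\tag{2.4}$$
where
$$\mathcal M(t,y)=\exp\Big(\frac{k(\tilde t-t)}{12}+\frac t2\sum_\nu\theta_\nu^2\Big),\qquad U_{al}=\sqrt{\frac2{k+2}}\,\sin\frac{\pi(2a+1)(2l+1)}{k+2}.$$
The matrix $U$ is symmetric and $U^2=1$.

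We also need the free version of (2.4). Call $\alpha=(r,\nu)$ with $r\in\mathbb Z+\frac12$ a *mode*. The triple product identity and Poisson summation give
$$\operatorname{tr}_{\mathcal F}e^{-t(\mathbb D-J_0^Y)}=\mathcal M(t,y)\prod_\alpha(1+w_\alpha),\qquad w_{(r,\nu)}=e^{-\tilde t|r|+2\pi i\operatorname{sgn}(r)\theta_\nu}.\tag{2.5}$$
Together with (R2), this explains why both factors of $G$ have the same matrix $U$ in (2.4).

## 3 Main results

### 3.1 Residual entropy

The partition function and the entropy of the impurity are
$$z(\beta)=\lim_{L\to\infty}\frac{\operatorname{tr}e^{-\beta\mathbb H_L}}{\operatorname{tr}_{\mathcal F}e^{-\beta\mathbb H_0}},\qquad \mathcal S_{\rm imp}(\beta)=(1-\beta\partial_\beta)\log z(\beta).$$
Being a difference of two entropies, $\mathcal S_{\rm imp}$ has no obvious sign or monotonicity.

**Theorem 3.1 (Existence of the residual entropy).** *Let $k\ge1$ and $\lambda\in\mathbb R$. Then $z$ exists and is continuously differentiable. The function $\mathcal S_{\rm imp}(\beta)+\frac{\pi kd}{3\beta}$ is non-negative and non-increasing. There are numbers $E$ and $g$ such that, as $\beta\to\infty$,*
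$$\mathcal S_{\rm imp}(\beta)\to\log g,\qquad \log z(\beta)=-\beta E+\log g+o(1),\tag{3.1}$$
*and*
$$1\le g\le2\exp\big(k\sqrt{3\pi d|\lambda|}\big).\tag{3.2}$$

*Remark 3.2.* The decrease of the boundary entropy was conjectured in [AL91b]. Friedan and Konechny [FK04] derived it from conformal Ward identities and left open whether the entropy is bounded below. Theorem 3.1 gives both properties for (1.1), by a different argument.

### 3.2 Effective spectrum

By (R2), the spin and channel labels of the free gas coincide. The fusion hypothesis says that the impurity changes the spin label by $\pm\frac12$. Accordingly, let
$$\mathcal H^{\rm eff}=\bigoplus_{|a-b|=1/2}\mathcal H_{ab}.$$

**Theorem 3.3 (Overscreening).** *Let $k\ge2$. There is $\lambda_0>0$, depending only on $k$ and $v$, such that the following holds for $0<\lambda<\lambda_0$.*

1. *The residual degeneracy is*
$$g=2\cos\frac{\pi}{k+2}.$$
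2. *For every $j$, the $j$-th eigenvalue of $\frac L{2\pi}(\mathbb H_L-E)$, counted with multiplicity, converges as $L\to\infty$ to the $j$-th eigenvalue of $\mathbb D$ on $\mathcal H^{\rm eff}$. The same holds within each isotypic subspace of $G$.*

*Remark 3.4.* For $k=2$ the residual entropy is $\frac12\log2$. The lowest excitation energies, in units of $2\pi/L$, tend to $0,\frac18,\frac12,\frac58$, with multiplicities $2,4,10,12$.

*Remark 3.5.* For $k=1$ our proof gives $g\in\{1,2\}$, and a limiting spectrum consisting of $g$ copies of the predicted one. It does not exclude $g=2$ in that case.

Finally, we consider the propagation of one fermion across the impurity. Let $u_\pm\ge0$ be nonzero test functions supported in $\pm x>d/2$. With $\langle\cdot\rangle$ the Gibbs state, define
$$\mathcal G_\lambda(\beta)=\lim_{L\to\infty}\int_0^\beta e^{i\pi\tau/\beta}\big\langle e^{\tau\mathbb H_L}\psi_\nu(u_+)e^{-\tau\mathbb H_L}\psi^*_\nu(u_-)\big\rangle\,d\tau .$$
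The ratio $\mathcal G_\lambda/\mathcal G_0$ is the one-particle scattering amplitude at the lowest Matsubara frequency. In a Fermi liquid its modulus tends to one.

**Corollary 3.6.** *Under the assumptions of Theorem 3.3,*
$$\lim_{\beta\to\infty}\frac{\mathcal G_\lambda(\beta)}{\mathcal G_0(\beta)}=\frac{\cos\frac{2\pi}{k+2}}{\cos\frac{\pi}{k+2}}\in[0,1).$$

## 4 Proof of Theorem 3.1

We need to control finite-size effects uniformly in the number of impurities. Consider $N$ spins, each coupled as in (1.1) to a translate of $v$. The translates are supported in consecutive intervals of length $d$. Together these fill a centered interval $I$ of length $D=Nd<L$.

Let $\mathbb H^{(N)}_L(y)$ be the resulting Hamiltonian, with two modifications:

- $\mathbb H_0$ is replaced by $\mathbb H_0-\frac{2\pi}LJ_0^Y$;
- each orbital of species $\nu$ is multiplied by $e^{2\pi i\theta_\nu x/L}$.

From now on $t=2\pi\beta/L$, so that $\tilde t=2\pi L/\beta$.

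The next statement is a rigorous form of the description of an impurity as an operator in the crossed channel; compare [BG04]. Several impurities on a chiral channel are also considered in [LAS20].

**Proposition 4.1 (Finite-size expansion).** *The function $z$ exists and is continuously differentiable. For finite sets $A$ of modes there are numbers $T_A$, independent of $L$ and $y$, such that*
$$\operatorname{tr}e^{-\beta\mathbb H_L^{(N)}(y)}=z(\beta)^N\,\mathcal M(t,y)\sum_AT_A\,w^A,\qquad w^A:=\prod_{\alpha\in A}w_\alpha .\tag{4.1}$$
*They satisfy $T_\emptyset=1$ and*
$$|T_A|\le\prod_{(r,\nu)\in A}4\pi|r|\,e^{2\pi|r|D/\beta}.\tag{4.2}$$

*Proof.* We repeatedly use the following consequence of Hölder's inequality for traces. In a Gibbs state, a time-ordered product of operators at imaginary times in $[0,\beta]$ has expectation bounded by the product of their norms.

*Step 1: Dyson series.* Divide the left side of (4.1) by the free trace (2.5) and expand in $\lambda$. By Wick's rule the result is a functional $\mathcal Z(C_L)$ of the free propagator $C_L=\langle\mathcal T\psi\psi^*\rangle$. Its term of order $n$ is $1/n!$ times an integral over $[0,\beta]^n$ of at most $\mathrm{const}^n$ summands. Each summand is a time-ordered spin trace times an $n\times n$ determinant of propagators smeared with the orbitals.

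We absorb the phases of the orbitals into $C_L$. At the frequency $\omega=2\pi r/\beta$, the propagator is then $i(\partial_x+\omega)^{-1}$, with boundary condition $u(x+L)=-e^{-2\pi i\theta_\nu}u(x)$. On the line, its kernel for $x\ne0$ is
$$C_\infty(x,\tau)=\frac i\beta\sum_{\omega:\,\omega x>0}\operatorname{sgn}(\omega)\,e^{-\omega(x+i\tau)}=\frac{i}{2\beta\sinh(\pi(x+i\tau)/\beta)}.\tag{4.3}$$
Summing over images gives, for $|x|\le D$,
$$C_L=C_\infty+\sum_\alpha\frac{w_\alpha}{1+w_\alpha}R_\alpha,\qquad R_{(r,\nu)}(x,\tau)=-\frac i\beta\operatorname{sgn}(\omega)\,e^{-\omega(x+i\tau)}.\tag{4.4}$$
Here $R_{(r,\nu)}$ acts only on species $\nu$. Since $x$ and $\tau$ are differences of arguments, it has rank one.

All minors of the smeared $C_L$ are bounded by 1, by Hölder's inequality. The same follows for $C_\infty$. By Gram's inequality, the minors of size $n$ of $\sum u_\alpha R_\alpha$ are bounded by $(\mathrm{const}\sum|u_\alpha|e^{|\omega|D})^n$. The determinant of a sum of two $n\times n$ matrices is a sum of at most $4^n$ products of minors. Hence $\mathcal Z(C_\infty+\sum u_\alpha R_\alpha)$ converges and is continuous in $u$ for this weighted $\ell^1$ norm.

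In particular $\mathcal Z(C_L)\to\mathcal Z(C_\infty)$, and the limit is positive because the interaction is bounded. For $N=1$ this defines $z$. After rescaling times to $[0,1]$, the smeared propagators have locally bounded $\beta$-derivatives. The bound on minors then allows termwise differentiation, so $z$ is continuously differentiable.

*Step 2: Expansion in modes.* A determinant is affine in any rank-one perturbation. Thus
$$(1+w)\,\mathcal Z\Big(C+\frac w{1+w}R_\alpha\Big)=\mathcal Z(C)+w\,\mathcal Z(C+R_\alpha).$$
Applying this to each mode in (4.4) yields
$$\mathcal Z(C_L)\prod_\alpha(1+w_\alpha)=\mathcal Z(C_\infty)\sum_AT_Aw^A,\qquad T_A:=\frac{\mathcal Z(C_\infty+\sum_{\alpha\in A}R_\alpha)}{\mathcal Z(C_\infty)}.\tag{4.5}$$
The passage from finitely many modes to all modes is justified by Step 1 and (4.2), which we prove next.

*Step 3: Bound on $T_A$.* Let $\alpha=(r,\nu)$ with $r>0$. Choose real, normalized test functions $u_-$ to the left of $I$ and $u_+$ to its right. For $r<0$ interchange the two sides. Inside time-ordered products, put
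$$\Psi_\alpha=\frac1\beta\int_0^\beta e^{i\omega\tau}\psi_\nu(u_+,\tau)\,d\tau,\qquad \bar\Psi_\alpha=\frac1\beta\int_0^\beta e^{-i\omega\tau}\psi^*_\nu(u_-,\tau)\,d\tau .$$
Let $\gamma_\pm=\int u_\pm e^{\mp\omega x}dx$ and $c=i\operatorname{sgn}(\omega)/\beta$. By (4.3), the free contractions on the line are, for $x\in I$,
$$\langle\mathcal T\Psi_\alpha\bar\Psi_{\alpha'}\rangle_0=\delta_{\alpha\alpha'}\,c\gamma_+\gamma_-,$$
$$\langle\mathcal T\psi_\nu(x,\tau)\bar\Psi_\alpha\rangle_0=c\gamma_-e^{-\omega(x+i\tau)},\qquad \langle\mathcal T\Psi_\alpha\psi^*_\nu(x,\tau)\rangle_0=c\gamma_+e^{\omega(x+i\tau)}.$$
Inserting $\prod_{\alpha\in A}\Psi_\alpha\bar\Psi_\alpha$ in the Dyson series adds $|A|$ rows and columns to each determinant. The Schur complement of the new diagonal block is exactly $C_\infty+\sum_{\alpha\in A}R_\alpha$. Therefore, in the interacting Gibbs state with $y=0$,
$$\lim_{L\to\infty}\Big\langle\mathcal T\prod_{\alpha\in A}\Psi_\alpha\bar\Psi_\alpha\Big\rangle=T_A\prod_{\alpha\in A}\langle\mathcal T\Psi_\alpha\bar\Psi_\alpha\rangle_0 .\tag{4.6}$$
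The left side has modulus at most 1. The supremum of $|c\gamma_+\gamma_-|$ over $u_\pm$ is $e^{-|\omega|D}/(2\beta|\omega|)$. This proves (4.2).

*Step 4: Factorization.* In view of (2.5) and (4.5), it remains to show that $\mathcal Z(C_\infty)=z^N$.

Move the last impurity to the right by $\zeta$, and fix the number of vertices at each impurity. By (4.3), the corresponding term of the Dyson series is holomorphic in a neighbourhood of $\operatorname{Re}\zeta\ge0$.

An imaginary shift of $\zeta$ can be undone by rotating all times of the last impurity modulo $\beta$. Its spin trace is unchanged by cyclicity. The signs from antiperiodicity cancel, since each vertex contributes one row and one column. The term is thus independent of $\operatorname{Im}\zeta$, hence constant.

As $\zeta\to+\infty$, the propagators to the other impurities vanish and the term factorizes. Induction on $N$ concludes the proof. ∎

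*Proof of Theorem 3.1.* Fix $\beta$, take $y=0$ and $L=Nd+\sqrt N$, and let $N\to\infty$. By (4.2), the sum over $A$ in (4.1) tends to 1. Hence
$$F(\beta):=\log z(\beta)+\frac{\pi kd}{6\beta}=\lim_{N\to\infty}\frac1N\log\operatorname{tr}e^{-\beta\mathbb H_L^{(N)}(0)}.$$
For any Hamiltonian $H$, the function $\log\operatorname{tr}e^{-\beta H}$ is convex and its quotient by $\beta$ is non-increasing. Both properties pass to $F$. Thus
$$\mathcal S:=F-\beta F'=\mathcal S_{\rm imp}+\frac{\pi kd}{3\beta}$$
is non-negative and decreases to a limit $\log g\ge0$. Integrating $(F/\beta)'=-\mathcal S/\beta^2$ gives (3.1), and also
$$2F(\beta)-F(2\beta)=2\int_1^2\mathcal S(s\beta)\,\frac{ds}{s^2}\ge\log g.\tag{4.7}$$
Since $|\log z(\beta)-\log2|\le\beta\|\mathbb V\|$, the left side is at most $\log2+3k|\lambda|\beta+\frac{\pi kd}{4\beta}$. Minimizing over $\beta$ gives (3.2). ∎

## 5 Proof of Theorem 3.3

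**The low-energy limit.** Put
$$K_L(y)=\frac L{2\pi}\big(\mathbb H^{(1)}_L(y)-E\big),\qquad K_L=K_L(0).$$
By (3.1) and (4.1), for fixed $t$ and $y$,
$$\operatorname{tr}e^{-tK_L(y)}=(g+o(1))\,\mathcal M(t,y)\sum_AT_Aw^A\qquad(L\to\infty).\tag{5.1}$$
The right side stays bounded by (4.2). Write $\|A\|=\sum_{(r,\nu)\in A}|r|$. For $\beta\ge2\pi d$ and $\tilde t\ge2$, the bound (4.2) also gives
$$\sum_{\|A\|\ge s}|T_Aw^A|\le C_s\,e^{-s\tilde t}.\tag{5.2}$$

Let $\epsilon_{L,1}\le\epsilon_{L,2}\le\dots$ be the eigenvalues of $K_L$. Choose an orthonormal eigenbasis $(e_j)$ of weight vectors, each lying in an irreducible $G$-subspace. We use it to identify the Hilbert spaces for all $L$ with $\ell^2(\mathbb N)$. Let $\mathcal D$ be the space of finite linear combinations of the $e_j$.

**Lemma 5.1 (Compactness).** *Every sequence $L\to\infty$ has a subsequence along which:*

- *$\epsilon_{L,j}\to\epsilon_j\in\mathbb R$, and $e^{-tK_L}\to e^{-tK}$ in trace norm for all $t>0$, where $Ke_j=\epsilon_je_j$;*
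- *$Q_L^X$ converges weakly to a bounded operator $Q^X$;*
- *each $\mathcal J_n^Xe_j$ converges in norm, and the weight and type of each $e_j$ are eventually constant.*

*The limits, again denoted by $\mathcal J_n^X$, satisfy (2.1) as forms on $\mathcal D$, and*
$$(K-\epsilon_j+n)\,\mathcal J_n^Xe_j=n\,Q^Xe_j.\tag{5.3}$$

*Proof.* The bound on $\operatorname{tr}e^{-tK_L/2}$ gives $e^{-t\epsilon_{L,j}}\le C_tj^{-2}$. So along a subsequence the eigenvalues converge in $(-\infty,\infty]$, and $e^{-tK_L}$ converges in trace norm. By (5.1) and (5.2), the limiting trace diverges as $t\to0$. Hence all $\epsilon_j$ are finite. The uniformly bounded $Q_L^X$ converge weakly along a further subsequence.

Let $X$ be Hermitian. By (2.3), equation (5.3) holds at finite $L$ up to an error $\mathcal O(n^2/L)$. If $n>\epsilon_j-\epsilon_1$, it follows that $\|\mathcal J_n^Xe_j\|$ is bounded in $L$. So is $\|\mathcal J_{-n}^Xe_j\|$, because
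$$\|\mathcal J_{-n}^Xe_j\|^2=\|\mathcal J_n^Xe_j\|^2+n\kappa(X,X).$$

For arbitrary $n$ we use $\mathfrak g=[\mathfrak g,\mathfrak g]$. Up to a constant, $\mathcal J_n^X$ is a sum of commutators of modes $n+m$ and $-m$, with $m$ as large as we wish. Thus each matrix element $\langle e_{j'},\mathcal J_n^Xe_j\rangle$ is bounded in $L$. Moreover, (2.3) gives
$$\|1(K_L>R)\,\mathcal J_n^Xe_j\|\le C_{n,j}/R$$
for large $R$, uniformly in $L$. Hence the vectors $\mathcal J^X_ne_j$ form a precompact family.

A diagonal argument gives norm convergence, and the relations pass to the limit. Finally, the bound on $\mathcal J_0^Xe_j$ leaves only finitely many weights and types for each $e_j$. ∎

We fix such a subsequence. Although the operators $Q_L^X$ do not obey the relations of $\mathfrak g$, their weak limits do.

**Proposition 5.2 (Quantization of the unscreened spin).** *For all $X,X'\in\mathfrak g$ we have $[Q^X,Q^{X'}]=Q^{[X,X']}$.*

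*Proof.* We may take $X$ and $X'$ Hermitian. By (5.3),
$$\mathcal J_n^Xe_j=n(K-\epsilon_j+n)^{-1}Q^Xe_j\longrightarrow Q^Xe_j\qquad(n\to+\infty).\tag{5.4}$$
The vectors $\mathcal J^X_{-n}e_j$ are unbounded, so we average over $n$. Let $c_n$ be proportional to $1/n$ for $M\le n\le M^2$ and zero otherwise, with $\sum c_n=1$. Then $\sum nc_n^2\to0$ as $M\to\infty$. Put $P_\pm^X=\sum c_n\mathcal J^X_{\pm n}$.

By (5.4), $P_+^Xe_j\to Q^Xe_j$ in norm. Taking adjoints, $P_-^Xe_j\to Q^Xe_j$ componentwise. By (2.1),
$$\|P_-^Xe_j\|^2=\|P_+^Xe_j\|^2+\kappa(X,X)\sum nc_n^2\longrightarrow\|Q^Xe_j\|^2,$$
so this convergence also holds in norm. Again by (2.1),
$$\langle P_-^Xe_{j'},P_+^{X'}e_j\rangle-\langle P_-^{X'}e_{j'},P_+^Xe_j\rangle=\sum_{m,n}c_mc_n\langle e_{j'},\mathcal J^{[X,X']}_{m+n}e_j\rangle .$$
Letting $M\to\infty$ and using (5.4) on the right proves the claim. ∎

The sign of the coupling enters in the next step.

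**Proposition 5.3 (Screening).** *If $\lambda>0$ is sufficiently small, depending only on $k$ and $v$, then $Q^X=0$ for all $X$.*

*Proof.* Let $\phi\in\mathcal D$ be normalized and view it as a state at finite $L$. Its energy exceeds the ground state energy by $\mathcal O(1/L)$. The latter is at most zero, as the trial state $\uparrow\otimes\,\Omega$ shows. Hence $\langle\phi,\mathbb H_0\phi\rangle\le C\lambda$ for large $L$.

Let $b$ be the part of $\psi_\nu(u)$ or $\psi^*_\nu(u)$ that annihilates $\Omega$, where $u\in\{v,xv\}$. Split $b$ into the momenta $|p|\le\delta$ and $|p|>\delta$. The first part has norm at most $C\sqrt\delta$, and the second is controlled by $\mathbb H_0/\delta$. With $\delta=\sqrt\lambda$,
$$\|b\phi\|\le C\sqrt\delta+C\big(\langle\phi,\mathbb H_0\phi\rangle/\delta\big)^{1/2}\le C\lambda^{1/4}.\tag{5.5}$$

For the third spin component, (2.2) reads
$$Q_L^3=S^3-\lambda\sum_{\ell=1}^3S^\ell B^\ell,\qquad B^\ell=i[s^\ell,J^3(x)].$$
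Each $B^\ell$ is quadratic in the fields smeared with $v$ and $xv$. After normal ordering, (5.5) allows us to replace it by its expectation in $\Omega$, at a cost $\mathcal O(\lambda^{1/4})$.

For $\ell=1,2$ this expectation vanishes, since $\operatorname{tr}\sigma^\ell\sigma^3=0$. For $\ell=3$, each of the $2k$ species contributes equally, and
$$\langle\Omega,B^3\Omega\rangle=\frac{2k}4\cdot\frac{2\pi}L\sum_{p<0}2\hat v(p)\hat v'(p)\longrightarrow\frac{k\varrho}2 .$$
Consequently, for small $\lambda>0$,
$$\|Q^3\|\le\frac12\Big(1-\frac{k\varrho\lambda}2\Big)+C\lambda^{5/4}<\frac12 .$$
For $X$ in $\mathfrak{sp}(k)$, the definition (2.2) gives directly $\|Q^X\|\le C_X\lambda$.

Now let $X$ be a root vector of $\mathfrak g$ and let $H$ be half its coroot, so that $[H,X]=X$. We have shown that $\|Q^H\|<\frac12$. Proposition 5.2 gives $\|Q^X\|\le2\|Q^H\|\,\|Q^X\|$, hence $Q^X=0$. The root vectors generate $\mathfrak g$. ∎

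**Identification of the representation.** Let $\lambda$ be as in Proposition 5.3. By (5.3), the $\mathcal J_n^X$ preserve $\mathcal D$ and satisfy $[K,\mathcal J_n^X]=-n\mathcal J_n^X$.

A highest weight vector of $G$ in the lowest eigenspace of $K$ generates one of the representations in (R1). Passing to the orthogonal complement and repeating, we decompose the space into copies of the $\mathcal H_{ab}$. On each copy, $K=\mathbb D+\eta$ for some constant $\eta$.

Let $n_{ab}$ be the number of copies of $\mathcal H_{ab}$. We constrain these numbers by comparing two expansions of the partition function, in the spirit of Cardy [Car89].

**Proposition 5.4.** *All $n_{ab}$ are finite, all the constants $\eta$ vanish, and*
$$n_{ab}=\sum_lU_{al}\,g_l\,U_{lb},\qquad g_l:=\sum_an_{a0}\frac{U_{al}}{U_{0l}},\qquad g_0=g.\tag{5.6}$$

*Proof.* By (2.4), $\chi_{ab}/\mathcal M\to U_{a0}U_{b0}>0$ for $y=0$ and $t\to0$. By (5.1) and (5.2), $\operatorname{tr}e^{-tK}/\mathcal M\to g$. Hence there are only finitely many copies.

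Let $n_{ab}(t)$ be the sum of $e^{-t\eta}$ over the copies of $\mathcal H_{ab}$, and put $\tilde n(t)=Un(t)U$. The entries of these matrices are entire functions of $t$.

*Step 1: Convergence for $y\neq0$.* Expanding the phases of the orbitals gives
$$K_L(y)=K_L-\mathcal J_0^Y+B_L,\qquad B_L=Q_L^Y+\mathcal O(1/L).$$
Here $B_L$ is uniformly bounded and tends weakly to zero. Put $A_L=K_L-\mathcal J_0^Y$, which is diagonal in our basis.

By (5.1), $\operatorname{tr}e^{-sA_L}$ is bounded in $L$ for all $s>0$ and all $y$. Applying this with $s/2$ and $2y$ gives $e^{-sA_L}\le Ce^{-sK_L/2}$. Thus $e^{-sA_L}$ converges in trace norm. It follows that $e^{-sA_L}B_Le^{-s'A_L}\to0$ in trace norm for $s,s'>0$.

Expand $\operatorname{tr}e^{-t(A_L+B_L)}$ in a Dyson series. By Hölder's inequality and dominated convergence, only the term of order zero survives. With (2.4) and (5.1), we conclude that
$$\sum_{l,l'}\tilde n_{ll'}(t)\,\tilde\chi_{ll'}=g\lim_L\sum_AT_Aw^A.\tag{5.7}$$
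The convergence is bounded in $y$, so we may compare Fourier coefficients.

*Step 2: The matrix $\tilde n$ is diagonal.* Each mode has $|r|\ge\frac12$, carries spin weight $\pm\frac12$, and carries one channel weight $\pm1$. A monomial $w^A$ of weight $m$ therefore satisfies
$$\|A\|\ge\max\big\{m_0,\tfrac12(m_1+\dots+m_k)\big\}.\tag{5.8}$$
For the same reason, the right side is a lower bound for $\mathbb D$ on vectors of weight $m$ in $\mathcal F$.

Suppose that $\tilde n_{ll'}\not\equiv0$ for some $l\ne l'$. Among such pairs choose one with minimal $\Delta=h_l+h'_{l'}$. By the last sentence of (R1),
$$\Delta<\max\{l,l'\}.$$
We extract from (5.7) the coefficient of the character of $G$ of type $(l,l')$, and let $t\to0$.

By Weyl's character formula, this coefficient is a finite alternating sum of Fourier coefficients. They are taken at weights which differ from the highest weight by sums of positive roots. Positive roots decrease neither $m_0$ nor $m_1+\dots+m_k$. By (5.8) and (5.2), the right side of (5.7) thus contributes $\mathcal O(e^{-\tilde t\max\{l,l'\}})$. On the left side there are three kinds of terms.

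- The diagonal terms also contribute $\mathcal O(e^{-\tilde t\max\{l,l'\}})$, since $\mathcal H_{aa}\subset\mathcal F$.
- The other non-vanishing off-diagonal terms contribute $\mathcal O(e^{-\tilde t(\Delta+1)})$. Indeed, their lowest level is at least $\Delta$ and has a different type.
- The chosen term contributes $\tilde n_{ll'}(t)\,e^{-\tilde t\Delta}(1+o(1))$.

Hence $\tilde n_{ll'}(t)=\mathcal O(e^{-c/t})$ for some $c>0$. This is impossible for a nonzero entire function.

*Step 3: Conclusion.* For $y=0$, (5.7) and (5.2) give $\tilde n_{00}(t)=g+\mathcal O(e^{-c/t})$. Hence $\tilde n_{00}\equiv g$. Since $\tilde n$ is diagonal, the column with index 0 of the identity $Un=\tilde nU$ reads
$$\tilde n_{ll}(t)=\sum_an_{a0}(t)\,U_{al}/U_{0l}.$$
For $l=0$, this is a constant sum of exponentials with positive coefficients. So all exponents occurring in the $n_{a0}(t)$ vanish. Then $\tilde n$ and $n$ are constant, all $\eta$ vanish, and (5.6) follows. ∎

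**Proof of the main theorem.** We need one more input, which is proved in Appendix A. Let $\Sigma$ be the span of the weight vectors with $m_0=\frac12$ and $m_1+\dots+m_k=0$.

**Lemma 5.5.** *For $\lambda>0$, the lowest eigenvalue of $\mathbb H_L$ on $\Sigma$ is attained by a vector of type $(\frac12,0)$.*

*Proof of Theorem 3.3.* Choose $\lambda_0$ so small that Proposition 5.3 applies and that (3.2) gives $g<1+\sqrt2$. By (5.6),
$$g=\sum_an_{a0}\,d_a,\qquad d_a:=\frac{\sin\frac{\pi(2a+1)}{k+2}}{\sin\frac\pi{k+2}}\ge1.\tag{5.9}$$
In particular some $n_{a0}$ is positive. The central element $(-1,-1)\in G$ acts as $-1$ on $\mathbb C^2\otimes\mathcal F$, hence also in the limit. So this $a$ lies in $\mathbb Z+\frac12$, and the sector $\Sigma$ of the limit space is nonzero.

It follows that the lowest eigenvalue of $K_L$ on $\Sigma$ stays bounded. By Lemma 5.5, the lowest eigenvalue of $K$ on $\Sigma$ is then attained by a vector $\phi$ of type $(\frac12,0)$.

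We claim that $\mathcal J_n^X\phi=0$ for $n>0$. This vector has lower energy than $\phi$, and the center of $G$ acts on it as on $\phi$. Every irreducible representation with this central character contains the weight $(\frac12;0,\dots,0)$. A nonzero $\mathcal J_n^X\phi$ would thus produce a vector in $\Sigma$ below the minimum.

Hence $\phi$ generates a copy of $\mathcal H_{\frac12,0}$, so $n_{\frac12,0}\ge1$. For $k\ge2$ we have $d_{1/2}=2\cos\frac\pi{k+2}\ge\sqrt2$. Any further summand in (5.9) would give $g\ge1+\sqrt2$. Therefore $n_{a0}=\delta_{a,1/2}$, and (5.6) yields
$$g_l=2\cos\frac{\pi(2l+1)}{k+2}.\tag{5.10}$$
The case $l=0$ is the first assertion.

The numbers (5.10) are the eigenvalues of the matrix $1(|a-b|=\frac12)$, and the columns of $U$ are the corresponding eigenvectors. By (5.6) this matrix equals $n_{ab}$. So the limit space is $\mathcal H^{\rm eff}$, and $K=\mathbb D$. The limit does not depend on the subsequence, which proves the second assertion. ∎

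## 6 Proof of Corollary 3.6

By (4.6), $\mathcal G_\lambda/\mathcal G_0=T_{\{\alpha\}}$ for the mode $\alpha=(\frac12,\nu)$. Fix $\tilde t\ge2$ and let $\beta\to\infty$ with $L=\tilde t\beta/2\pi$. Since all subsequences have the same limit, (5.7) becomes
$$\lim_{\beta\to\infty}\sum_AT_Aw^A=\sum_l\frac{g_l}{g_0}\,\tilde\chi_{ll}.$$
Take the Fourier coefficient of $e^{2\pi i\theta_\nu}$. On the left, the only contributing set with $\|A\|<1$ is $\{\alpha\}$. On the right, the only contributing state with $\mathbb D<1$ is a one-particle state, which lies in $\mathcal H_{\frac12\frac12}$. Multiplying by $e^{\tilde t/2}$ and using (5.2), we find
$$\limsup_{\beta\to\infty}\Big|T_{\{\alpha\}}-\frac{g_{1/2}}{g_0}\Big|\le Ce^{-\tilde t/2}.$$
The left side does not depend on $\tilde t$. Let $\tilde t\to\infty$ and insert (5.10). ∎

## A Quantum numbers of the lowest state

We use Lieb's spin-reflection positivity [Lie89], which was applied to Kondo lattices in [Tsu97]. The representation of the exchange interaction as a square is taken from [Ass99].

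*Proof of Lemma 5.5.* We must show that two minima agree: that over $\Sigma$, and that over its vectors of type $(\frac12,0)$. Freeze all but the $2M$ momenta closest to zero in their Fermi sea occupation. This gives finite-dimensional $G$-invariant subspaces, on which both minima converge as $M\to\infty$. So it suffices to treat the truncated model. By continuity, we may assume that the real, even coefficients $\hat v(p)$ are all nonzero.

We show that the ground state in $\Sigma$ is unique for all $\lambda>0$. For $\lambda=0$ it is also unique, and of type $(\frac12,0)$. The Casimir operators of $SU(2)$ and $Sp(k)$ preserve $\Sigma$ and commute with the Hamiltonian. The lemma then follows by continuity in $\lambda$.

Represent the impurity by two fermions $f_\pm$ with total occupation $n_f=1$. Without imposing this constraint, define
$$\tilde{\mathbb H}=\mathbb H_0-\frac\lambda4\sum_\mu(B_{+\mu}+B_{-\mu})^2,\qquad B_{\sigma\mu}=\psi^*_{\sigma\mu}(v)f_\sigma+f^*_\sigma\psi_{\sigma\mu}(v).$$
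This operator preserves the parity of $n_f$. On $n_f=1$, the sum of squares equals $k\|v\|^2-4\,\mathbf S\cdot\mathbf s$. There $\tilde{\mathbb H}$ is our Hamiltonian up to a constant.

The transformation $a_{p,-,\mu}\mapsto a^*_{-p,-,\mu}$, $f_-\mapsto-f_-^*$ leaves $\tilde{\mathbb H}$ invariant. It maps $\Sigma$ onto the states with even $n_f$ and with $q=Mk+1$ particles of each spin.

Identify states having $q$ particles of each spin with matrices $W$ on $\bigwedge^q\mathbb C^{2Mk+1}$. Let $h$ be the one-particle kinetic energy, extended by $hf=0$. Up to a constant, $\tilde{\mathbb H}$ acts as
$$W\mapsto AW+WA-\frac\lambda2\sum_\mu B_\mu WB_\mu,\qquad A=d\Gamma(h)-\frac\lambda4\sum_\mu B_\mu^2 .$$
Here $B_\mu=d\Gamma(v_\mu f^T+fv_\mu^T)$, and $v_\mu$ is the orbital in channel $\mu$. All these matrices are real and symmetric.

The matrices $A$ and $B_\mu$ have no nontrivial common invariant subspace. To see this, let $R$ be the reflection $p\mapsto-p$. The vectors $h^nv_\mu$ span $\mathbb C^{2Mk}$. Iterated commutators with $h$ therefore produce $uf^T+f(Ru)^T$ for every $u\in\mathbb C^{2Mk}$. These matrices generate the Lie algebra $\mathfrak{so}(2Mk+1,\mathbb C)$ of the bilinear form $R\oplus(-1)$. In odd dimension, this algebra acts irreducibly on every exterior power.

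The ground space is spanned by Hermitian matrices. If $W$ is a Hermitian ground state, so is $|W|$, because
$$\operatorname{tr}WB_\mu WB_\mu\le\operatorname{tr}|W|B_\mu|W|B_\mu .$$
Thus $P=|W|-W\ge0$ solves the eigenvalue equation. Let $\xi\in\ker P$. Taking the expectation of that equation in $\xi$ gives $PB_\mu\xi=0$. Applying the equation to $\xi$ then gives $PA\xi=0$. By irreducibility, either $P=0$ or $P$ is invertible.

Every Hermitian ground state is therefore semidefinite and has nonzero trace. Two independent ones would have a traceless linear combination, so the ground state is unique. Its diagonal entries describe states with even $n_f$, so it lies in the image of $\Sigma$. ∎

## B Form factors of unbounded range

For a real, even Schwartz function $v$ with $\|v\|_2\le1$ and $\hat v(0)\neq0$, define the model by $\psi_\nu(v)=\sqrt{2\pi/L}\,\sum_p\hat v(p)\,a_{p,\nu}$.

**Proposition B.1.** *For such $v$ and $|\lambda|\le1$, the expansion $\log z(\beta)=-\beta E+\log g+o(1)$ holds, and Theorem 3.3 remains valid.*

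*Proof.* Let $v_d=\chi(\cdot/d)\,v$, where $\chi\in C_c^\infty((-\frac12,\frac12))$ is even, takes values in $[0,1]$, and equals 1 near zero. Replacing $v$ by $v_d$ changes $\mathbb V$ by $\mathcal O(d^{-\infty})$ in norm, uniformly in $L>d$. Hence $z$ and $E=-\lim\beta^{-1}\log z$ exist, and
$$|\log z-\log z_d|\le\beta\,\mathcal O(d^{-\infty}).$$

Put $\sigma(\beta)=2\log z(\beta)-\log z(2\beta)$. For $v_d$, the expression (4.7) is non-negative and non-increasing. Taking $d=\sqrt\beta$, we obtain for $1\le\beta\le\beta'\le2\beta$
$$-C\beta^{-1/2}\le\sigma(\beta')\le\sigma(\beta)+C\beta^{-1/2}.$$
Summing over dyadic scales extends this to all $\beta'\ge\beta$. So $\sigma$ converges to a number $\log g\ge0$. The telescoping identity
$$\log z(\beta)=-\beta E+\sum_{j\ge0}2^{-j-1}\sigma(2^j\beta)$$
gives the expansion. Moreover $\log g\le\log2+C|\lambda|\beta+C\beta^{-1/2}$ for all $\beta\ge1$. Thus $g<1+\sqrt2$ for small $\lambda$.

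Now replace $v$ by $v_d$ with $d=\sqrt L$ in Section 5. This changes $K_L$ by $o(1)$ in norm. Since $d/\beta\to0$ and $e^{\beta E}z_d(\beta)\to g$ at fixed $t$, both (5.1) and (5.2) hold. The remaining estimates use only finitely many Schwartz seminorms of $v_d$, and $v_d\to v$ in the Schwartz space. The proof therefore applies unchanged. ∎
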